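\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\HP}{\mathcal H^k_P}
\newcommand{\U}{\mathcal U}
\newcommand{\T}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\restr}{\mathbin{\llcorner}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title{The parabolic density theorem for measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Preiss's density theorem in space-time, in every dimension and codimension. A Radon measure on $\R^n\times\R$ has a positive and finite $k$-density almost everywhere if and only if $k$ is an integer and the measure is parabolic $k$-rectifiable. This holds for every metric $N(|x-y|,|t-s|^{1/2})$ given by an absolute norm $N$, with one exception: $k=2$ and the unit ball has a flat top. In that case, which contains the known counterexample for the max metric, we also determine all measures that have a density.
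\end{abstract}

\maketitle

\section{Introduction}

We determine the Radon measures $\mu$ on parabolic space-time $\R^n\times\R$ for which
\begin{equation}\label{eq:density}
 0<\lim_{r\downarrow0}\frac{\mu(P(z,r))}{r^k}<\infty\qquad\text{for $\mu$-a.e.\ }z,
\end{equation}
where $P(z,r)$ is a parabolic ball. This condition is sensitive to the exact shape of the balls, and several shapes are in common use. They come from
\[
 |x|+|t|^{1/2},\qquad (|x|^2+|t|)^{1/2},\qquad (|x|^4+t^2)^{1/4},\qquad \max\{|x|,|t|^{1/2}\};
\]
see \cite{HLN03}, \cite{Mat22}, \cite{MMP26} and \cite{Koi26}, respectively. The third is the Kor\'anyi norm. We treat all four at once, together with every other metric of the form \eqref{eq:metric}. We prove three theorems.

\begin{enumerate}
\item \emph{Parabolic density theorem} (Theorem~\ref{thm:main}). Condition \eqref{eq:density} holds if and only if $k$ is an integer and $\mu$ is parabolic $k$-rectifiable. For the first three metrics above this is true for all $k$. For the max metric it is true for all $k\ne2$.

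\item \emph{The exceptional dimension} (Theorem~\ref{thm:two}). If $k=2$ and the top of the unit ball is a flat disk of radius $\kappa$, the theorem remains true once we also allow graphs over the time axis whose $1/2$-H\"older constant is at most $\kappa$, up to an arbitrarily small error.

\item \emph{Pinched densities} (Theorem~\ref{thm:pinched}). If the ratio of the upper and lower densities is close enough to one, then $k$ is an integer and $\mu$ is carried by parabolic Lipschitz graphs with controlled slopes.
\end{enumerate}

\begin{remark}
\begin{enumerate}
\item The closest earlier result is due to Merlo, Mourgoglou and Puliatti \cite[Theorem~1.1]{MMP26}, who proved Theorem~\ref{thm:main} for the Kor\'anyi metric in codimension one, that is, for $k=n+1$. To our knowledge, the problem was open in higher codimension, and for the other metrics also in codimension one, apart from the counterexample discussed next.

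\item The same authors showed that the density theorem fails for the max metric when $n=1$ and $k=2$ \cite[Theorem~1.2]{MMP26}. Koirala \cite{Koi26} lists this among the basic differences between the parabolic and Euclidean theories. Our results show that the failure occurs in one dimension only, and describe it completely.

\item Jones square functions characterize \emph{regular} parabolic rectifiability \cite{Koi26}; see also \cite{BGHH26}. Densities characterize the larger class introduced by Mattila \cite{Mat22}. The lacunary curve of \cite[Section~3]{Koi26} lies in the second class and not in the first.
\end{enumerate}
\end{remark}

\subsection{Historical background}
In Euclidean space, the relation between densities and rectifiability was discovered by Besicovitch. Marstrand \cite{Mar64} proved that \eqref{eq:density} forces $k$ to be an integer and produces one flat tangent at almost every point. Mattila \cite{Mat75} proved rectifiability when the density is that of a plane, and Preiss \cite{Pre87} proved it in general. The core of Preiss's proof is a study of the moments of uniform measures, which shows that the flat ones are isolated from the others. See \cite{DeL08,Mat95} for expositions and \cite{Pig26} for recent related work.

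Much less is known for other metrics. Lorent \cite{Lor03} obtained a partial result for cubes in $\R^3$. In the Heisenberg groups with the Kor\'anyi metric, Chousionis and Tyson \cite{CT15} proved Marstrand's theorem by the method of Kirchheim and Preiss \cite{KP02}. Flatness of tangents in codimension one is due to Merlo \cite{Mer22}, and the first Heisenberg group was completed in \cite{AM22}. In space-time, Mattila \cite{Mat22} developed parabolic rectifiability and proved that rectifiable sets have densities. Besides the results above, \cite{MMP26} contains a Marstrand--Mattila criterion in all dimensions. For parabolic versions of Marstrand's theorem see \cite{MMP26} and the appendix of \cite{Sur26}.

\subsection{Main difficulties}
\begin{enumerate}[label=(D\arabic*)]
\item \emph{No moment calculus.} The proofs in \cite{Pre87,Mer22,MMP26} use that a power of the distance is a polynomial. Our distances need not even be differentiable, and the supports of uniform measures need not be analytic (Example~\ref{ex:weier}). We do not know whether flat measures are isolated, and we avoid this question.

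\item \emph{Holes in the projection.} The density gives information only about balls centered on the support. The projection of a nearly flat support may have holes, and the mass missing there could offset the mass gained from bending.

\item \emph{Corners of the ball.} For a ball with corners, the error made in interpolating across a hole of size $\ell$ is of order $\ell^2$. This is also the order of the gain from bending, so size estimates alone do not suffice.
\end{enumerate}

\subsection{Key ideas}
The touching argument in (I1) is Marstrand's. Comparing a measure with its projection goes back to the Marstrand--Mattila criterion, and the stopping time in (I2) is of the kind used by David and Semmes \cite{DS93}.

\begin{enumerate}[label=(I\arabic*)]
\item \emph{One good tangent} (D1). A tangent measure that lies in the smallest possible subspace gives no mass to the corners of the balls. We may therefore differentiate, and we find a tangent on which a projection is an isometry.

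\item \emph{A martingale of projected masses} (D2). Projections shorten distances. We show that a nearly flat uniform measure projects to a measure whose smooth averages exceed one, up to an error much smaller than the gain from bending. Suitable averages form a martingale across scales. It starts near one, so it can seldom gain, and hence the measure can seldom bend.

\item \emph{Curvature of the corners} (D3). As the radius varies, a corner of the ball sweeps out a paraboloid $|x|^2=c^2|t|$. The decay of the Fourier transform of measures on paraboloids improves the error from $O(\ell^2)$ to $o(\ell^2)$. Here the anisotropy of time works in our favor.
\end{enumerate}

\subsection*{LLM usage}
This paper was written by a language model. Its proofs have not been machine-checked.

\section{Characterization by densities}

\subsection{Metrics, models and graphs}
Fix $n\ge1$ and a norm $N$ on $\R^2$ with $N(a,b)=N(|a|,|b|)$ and $N(1,0)=N(0,1)=1$. Such a norm is nondecreasing in $|a|$ and $|b|$. We write $z=(x,t)$ and $w=(y,s)$ for points of $\R^n\times\R$, and use the metric $\|z-w\|$, where
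\begin{equation}\label{eq:metric}
 \|(x,t)\|=N(|x|,|t|^{1/2}).
\end{equation}
Let $P(z,r)$ be its open balls, $\HP$ its Hausdorff measures, and $\delta_r(x,t)=(rx,r^2t)$. For real $k>0$, the lower and upper limits in \eqref{eq:density} are denoted by $\Theta_*(z)$ and $\Theta^*(z)$.

The function $q(c)=N(c,1)$, $c\ge0$, is convex, nondecreasing and $1$-Lipschitz, and $q(c)\ge\max\{1,c\}$. Its right derivative $q'$ is therefore at least $1/2$ on $[2,\infty)$. The number
\[
 \kappa=\max\{c\ge0:q(c)=1\}\in[0,1]
\]
is the radius of the flat top of the unit ball, and $q'>0$ on $(\kappa,\infty)$. If $N$ is the $\ell^p$ norm, then $\kappa=0$ for $p<\infty$ and $\kappa=1$ for $p=\infty$.

A \emph{model} is a subspace $W\times\{0\}$ (horizontal, of dimension $\dim W$) or $W\times\R$ (vertical, of dimension $\dim W+2$), where $W\subset\R^n$ is linear. Given a model $L$, we write $z'=\pi(z)$ for the orthogonal projection onto $L$, and put
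\[
 z''=z-z',\qquad \Delta(z)=\|z\|-\|z'\|\in[0,\|z''\|],\qquad P_L(a,r)=P(a,r)\cap L.
\]
Let $\sigma$ be Lebesgue measure on $L$, normalized by $\sigma(P_L(0,1))=1$. Set $\kappa_L=\kappa$ if $L$ is the time axis $\{0\}\times\R$, and $\kappa_L=0$ otherwise.

\begin{definition}[\cite{Mat22}]
A set $\Gamma$ is a \emph{graph over $L$ of slope at most $\alpha$} if $\|z''-w''\|\le\alpha\|z'-w'\|$ for all $z,w\in\Gamma$. A Radon measure $\mu$ is \emph{parabolic $k$-rectifiable} if $\mu\ll\HP$ and, for every $\alpha>0$, it is concentrated on countably many graphs of slope at most $\alpha$ over $k$-dimensional models.
\end{definition}

Rectifiability does not depend on $N$. On a graph of slope at most $\kappa_L+\alpha$ we have
\begin{equation}\label{eq:bilip}
 \|z'-w'\|\le\|z-w\|\le(1+\alpha)\|z'-w'\|.
\end{equation}

\subsection{The parabolic density theorem}

\begin{theorem}[Parabolic density theorem]\label{thm:main}
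Let $k>0$, and assume that $k\ne2$ or $\kappa=0$. For a nonzero Radon measure $\mu$ on $\R^n\times\R$ the following are equivalent:
\begin{enumerate}
\item $\mu$ satisfies \eqref{eq:density};
\item $k\in\{1,\dots,n+2\}$ and $\mu$ is parabolic $k$-rectifiable.
\end{enumerate}
\end{theorem}

In particular, for $k\ne2$ the existence of the density for one of the metrics \eqref{eq:metric} implies its existence for all of them. For measures on a time slice, Theorem~\ref{thm:main} is Preiss's theorem. Our proof uses neither that theorem nor the Marstrand--Mattila criterion.

\begin{theorem}[The exceptional dimension]\label{thm:two}
Let $k=2$. A Radon measure $\mu$ satisfies \eqref{eq:density} if and only if $\mu\ll\mathcal H^2_P$ and, for every $\alpha>0$, it is concentrated on countably many graphs of two kinds: over horizontal planes with slope at most $\alpha$, and over the time axis with slope at most $\kappa+\alpha$.
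\end{theorem}

Both results will be deduced from the next one.

\begin{theorem}[Pinched densities]\label{thm:pinched}
For $k>0$ and $0<\alpha<1$ there is $\eta=\eta(n,N,k,\alpha)>0$ with the following property. Let $\mu$ be a nonzero Radon measure with
\[
 0<\Theta^*\le(1+\eta)\Theta_*<\infty\qquad\mu\text{-a.e.}
\]
Then $k\in\{1,\dots,n+2\}$, and $\mu$ is concentrated on countably many graphs, each over a $k$-dimensional model $L$ and of slope at most $\kappa_L+\alpha$.
\end{theorem}

In Euclidean space a sufficiently small pinching already implies rectifiability \cite{Pre87}. The following example, a variant of the one in \cite{MMP26}, shows that this is false in space-time. It also shows that the exception in Theorem~\ref{thm:main} is needed whenever $\kappa>0$.

\begin{example}\label{ex:weier}
Let $f(t)=\eps\sum_{j\ge0}2^{-j}\cos(4^jt)$, so that $|f(t)-f(s)|\le C\eps|t-s|^{1/2}$. Let $\mu$ be the image of $\frac12dt$ under $t\mapsto(f(t)e_1,t)$, and let $k=2$. Then $\Theta^*\le(1+C\eps)^2\Theta_*$. If $C\eps\le\kappa$, then $\mu(P(z,r))=r^2$ for all $z\in\supp\mu$ and $r>0$.

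Take a Schwartz function $\varphi$ such that $\int\varphi(s)e^{i\xi s}ds$ equals $1$ at $\xi=1$ and vanishes for $|\xi-1|\ge1/2$. Then
\[
 \Bigl|\int2^j\bigl(f(t+4^{-j}s)-f(t)\bigr)\varphi(s)\,ds\Bigr|=\frac\eps2\qquad\text{for all $t$ and $j$.}
\]
At a density point of a set on which $f$ has $1/2$-H\"older constant $\alpha$, the upper limit of the left side is at most $C\alpha$. So graphs of small slope over the time axis are $\mu$-null. A horizontal graph of small slope meets $\supp\mu$ in at most one point. Hence $\mu$ is not rectifiable.
\end{example}

\section{Uniform measures}

Constants $c,C>0$ depend only on $n,N,k$, unless other parameters are displayed. We fix a metric for the weak convergence of Radon measures, and put $\mu_{z,r}(A)=r^{-k}\mu(z+\delta_rA)$. A \emph{tangent} of $\mu$ at $z$ is a limit of $\mu_{z,r_i}$ with $r_i\downarrow0$.

Let $\U^\eta$ be the set of measures $\lambda$ with $0\in\supp\lambda$ and
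\[
 r^k\le\lambda(P(z,r))\le(1+\eta)r^k\qquad(z\in\supp\lambda,\ r>0).
\]
The members of $\U=\U^0$ are called \emph{uniform}. Each $\U^\eta$ is compact, and convergence in it implies local Hausdorff convergence of the supports. We write $E=\supp\lambda$. A family $\T$ of measures is \emph{invariant} if $\lambda_{z,r}\in\T$ whenever $\lambda\in\T$, $z\in E$ and $r>0$.

Fix a smooth function $g_0$ on $[0,\infty)$ with $g_0'<0$ on $[0,1)$ and $g_0=0$ on $[1,\infty)$. Put $g(r)=g_0(r^4)$ and $G(z)=g(\|z\|)$, and normalize so that $k\int_0^1g(r)r^{k-1}dr=1$. Then
\begin{equation}\label{eq:one}
 \int G(z-w)\,d\lambda(w)=1\qquad(\lambda\in\U,\ z\in E).
\end{equation}

\subsection{Tangents and projections}
The first lemma is due to Preiss in the Euclidean case. We recall the argument.

\begin{lemma}\label{lem:tan}
Suppose that $0<\Theta^*\le(1+\eta)\Theta_*<\infty$ $\mu$-a.e. For $\mu$-a.e.\ $z$, the tangents of $\Theta_*(z)^{-1}\mu$ at $z$ form a nonempty compact invariant subset of $\U^\eta$.
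\end{lemma}

\begin{proof}
The Lebesgue density theorem holds for $\mu$, since $\mu$ is asymptotically doubling at almost every point \cite[Theorem~3.4.3]{HKST15}. For $O$ in a countable base of the weak topology and $i\ge1$, let $A_{O,i}=\{z:\mu_{z,r}\notin O\text{ for all }r<1/i\}$. Almost every $z$ is a density point of each of these closed sets to which it belongs.

Fix such a $z$. Let $\lambda=\lim\mu_{z,r_j}$ be a tangent and let $w\in\supp\lambda$. If $\lambda_{w,r}$ is not a tangent, then $\lambda_{w,r}\in O$ and $z\in A_{O,i}$ for some $O,i$. There are $z_j\in A_{O,i}$ with $\delta_{1/r_j}(z_j-z)\to w$, and then $\mu_{z_j,rr_j}\to\lambda_{w,r}$, a contradiction. This proves invariance. The mass bounds hold for balls centered at the origin, and hence for all balls centered on the support. Compactness follows from these bounds.
\end{proof}

In the next two lemmas $\lambda\in\U$, and $L$ is a model of dimension $k$.

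\begin{lemma}\label{lem:iso}
Suppose that $\pi$ is an isometry on $E\cap P(0,R)$, where $0<R\le\infty$. Then $\pi_\#(\lambda\restr P(0,R))=\sigma\restr P_L(0,R)$, and $E\cap P(0,R)$ is a graph of slope at most $\kappa_L$.
\end{lemma}

\begin{proof}
The image $Y$ of $E\cap P(0,R)$ is relatively closed in $P_L(0,R)$. The projected measure gives mass $r^k$ to small balls centered on $Y$, so by differentiation it equals $\sigma\restr Y$. It gives mass $r^k$ to $P_L(0,r)$ for all $r<R$. Hence $Y=P_L(0,R)$.

If $L$ is the time axis, the slope bound is the definition of $\kappa$. Otherwise write $x',y'$ for the spatial parts of $z',w'$. If $L$ is horizontal, then $|x-y|\le|x'-y'|$ and $|t-s|\le|x'-y'|^2$ on $E\cap P(0,R)$, so $z''$ is constant. If $L=W\times\R$ with $W\ne0$, then $z''=w''$ whenever $|x'-y'|>|t-s|^{1/2}$. Two nearby points of $Y$ are both in this position relative to a third one. So $z''$ is a locally constant function of $z'$, and it vanishes.
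\end{proof}

\begin{lemma}\label{lem:hole}
There is $C_0\ge1$ with the following property. Let $z\in E$, $a\in L$ and $\ell=\|z'-a\|>0$. If $P_L(a,\ell)$ does not meet $\pi(E\cap P(z,C_0\ell))$, then $\Delta(w_1-w_2)>\ell/C_0$ for some $w_1,w_2\in E\cap P(z,C_0\ell)$.
\end{lemma}

\begin{proof}
We may take $z=0$ and $\ell=1$. Counterexamples with $C_0\to\infty$ subconverge to a uniform measure on whose support $\pi$ is an isometry that is not onto $L$. This contradicts Lemma~\ref{lem:iso}.
\end{proof}

\subsection{Existence of one good tangent}
We use two classical facts. First, a measure on Euclidean space that gives mass $r^m$, $m>0$, to every ball of radius $r$ centered on its support has integer $m$, and has at some point a tangent that is Lebesgue measure on an $m$-plane (Marstrand; see \cite[Chapter~14]{Mat95}). Second, two uniform measures with the same support coincide (Christensen; see \cite[Theorem~3.4]{Mat95}).

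\begin{proposition}\label{prop:flat}
Let $\T\subset\U$ be nonempty, compact and invariant. Then there are $\lambda\in\T$ and a model $L$ of dimension $k$ such that $\pi$ is an isometry on $\supp\lambda$. In particular, $k\in\{1,\dots,n+2\}$.
\end{proposition}

\begin{proof}
Among the models of any dimension that contain the support of a member of $\T$, choose one, $M$, of least linear dimension. Discard the members not supported in $M$. The remaining family is still compact and invariant, so it contains the tangents of its members at points of their supports. If $M$ is horizontal or the time axis, its balls are Euclidean and Marstrand's theorem applies. So let $M=W\times\R$ with $d=\dim W\ge1$.

\emph{Step 1: a balancing identity.} No $\lambda\in\T$ gives positive mass to a time slice, to a vertical hyperplane of $M$, or to a translate of a paraboloid $\{|x|=c|t|^{1/2}\}$ with $c>0$. Indeed, a tangent at a density point of such a set, other than the vertex, would be supported in a smaller model. In particular, vertical lines are null.

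Fix $z\in E$. Since $q$ is differentiable outside a countable set, the function $\|\cdot-w\|$ is differentiable at $z$ for $\lambda$-a.e.\ $w$. It is also $1$-Lipschitz. By dominated convergence, the function $f=\int g(\|\cdot-w\|/r)\,d\lambda(w)$ satisfies
\[
 f(z+(\xi,\tau))=f(z)-b\cdot\xi+o(\|(\xi,\tau)\|),\qquad b=\int A_r(z-w)(x-y)\,d\lambda(w)\in W,
\]
where
\[
 A_r(z)=-\frac{g'(\|z\|/r)\,q'(|x|/|t|^{1/2})}{r|x|}\ge0.
\]
Since $f$ is constant on $E$, the tangents at $z$ are supported in $b^\perp\times\R$. By minimality,
\begin{equation}\label{eq:balance}
 \int A_r(z-w)(x-y)\,d\lambda(w)=0\qquad(\lambda\in\T,\ z\in E,\ r>0).
\end{equation}
Up to the null sets above, $A_r(z)>0$ exactly when $\|z\|<r$ and $|x|>\kappa|t|^{1/2}$.

\emph{Step 2: product supports.} Suppose that some $\lambda\in\T$ has support $W\times T$. It is then invariant under translations by $W$, so $\lambda=dx\times\lambda_1$. The measure $\lambda_1$ has no atoms by Step~1, and hence $k>d$. For $t\in T$ and $\max\{d,k-1\}<m<k$ we have
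\[
 \int\bigl(\|(0,t)-w\|^{-m}-\|w\|^{-m}\bigr)\,d\lambda(w)=0.
\]
To see this, note that the integral converges absolutely, and that it vanishes if $r^{-m}$ is replaced by $(r^{-m}-R^{-m})_+$. Integrating over $W$ gives $\int(|t-s|^{-\zeta}-|s|^{-\zeta})\,d\lambda_1(s)=0$, where $\zeta=(m-d)/2$. Thus the function
\[
 R\mapsto\lambda_1((t-R,t+R))-\lambda_1((-R,R))
\]
has an absolutely convergent Mellin transform that vanishes on an interval. So the function is zero almost everywhere. As in \cite{KP02}, the entire function $t\mapsto\int e^{-(t-s)^2}d\lambda_1(s)$ is then constant on the uncountable set $T$, and hence on $\R$. Therefore $\lambda_1$ is a multiple of Lebesgue measure, and we may take $L=M$.

\emph{Step 3: the remaining case.} Now take $\lambda\in\T$ and points $(x_0,t_0)\in E$ and $(x_1,t_0)\in M\setminus E$. Minimize $|x-x_1|^2+\Lambda|t-t_0|^2$ over $E$. For large $\Lambda$, a minimizer has $t$ close to $t_0$, so $x\ne x_1$. A tangent at this point, which we again call $\lambda$, is supported in a half-space $\{y\cdot e\ge0\}$ with $0\ne e\in W$. The boundary of the half-space is null. Hence \eqref{eq:balance} at $z=0$ forces $A_r=0$ $\lambda$-a.e.\ for each $r$, that is,
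\[
 E\subset\{|y|\le\kappa|s|^{1/2}\}.
\]
Since vertical lines are null, $\kappa>0$.

Let $\vartheta(t)=(1+t^2)^{-k-1}$. Then $(1+|x|)\vartheta(t)$ is $\lambda$-integrable, and $|y|\,|\vartheta(t)-\vartheta(s)|\le C|t-s|\vartheta(t)$ for $z,w\in E$ with $\|z-w\|\le1$. Pair \eqref{eq:balance} with $\vartheta(t)x$, integrate in $z$ and symmetrize. For $r\le1$ this gives
\begin{align*}
 0&=\iint A_r(z-w)\,(x-y)\cdot\bigl(\vartheta(t)x-\vartheta(s)y\bigr)\,d\lambda\,d\lambda\\
 &\ge\iint A_r(z-w)\,\vartheta(t)\,|x-y|\bigl(|x-y|-C|t-s|\bigr)\,d\lambda\,d\lambda.
\end{align*}
Where $A_r(z-w)>0$ we have $|t-s|\le r|x-y|/\kappa$. So for small $r$ we get $A_r(z-w)=0$ for almost all pairs. It follows that $|x-y|\le\kappa|t-s|^{1/2}$ for all $z,w\in E$ with $\|z-w\|<r$. The projection onto the time axis is therefore an isometry on the support of any tangent at the origin. The projected measure is uniform on the time axis, so $k=2$ by Marstrand's theorem.
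\end{proof}

\section{The mass of a projection}\label{sec:key}

Fix a model $L$ of dimension $k$. We call $L$ \emph{pure} if it is horizontal or the time axis, and \emph{mixed} otherwise. Put $D(z)=\Delta(z)$ in the pure case and $D(z)=\|z''\|^2$ in the mixed case. We measure bending by the weakly continuous functional
\[
 e(\mu)=\iint\chi(z)\chi(w)D(z-w)\,d\mu(z)\,d\mu(w),\qquad\chi(z)=\min\{1,(2-\|z\|)_+\}.
\]

Convolutions are taken on $L$, and a function $F$ is identified with the measure $F\sigma$. The functions $G_j=2^{jk}G\circ\delta_{2^j}$ are even probability densities on $L$. So are the infinite convolutions
\begin{equation}\label{eq:Psi}
 \Psi_j=G_j*G_{j+1}*G_{j+2}*\cdots=G_j*\Psi_{j+1}.
\end{equation}
The function $\Psi_j$ is a dilate of $\Psi_0$ and is supported in $\overline{P_L(0,2^{1-j})}$. It is smooth: $G$ has integrable first derivatives on $L$, so the Fourier transform of $\Psi_j$ decays faster than any power. Set $R=2^7$ and $r_0=2^{-6}$.

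\begin{proposition}\label{prop:key}
Let $0<\beta<1$. For every sufficiently small $\eps>0$ there is $\gamma>0$ with the following property. Let $\lambda\in\U$ satisfy $e(\lambda_{0,R})\le\eps$, and let $\nu=\pi_\#(\lambda\restr P(0,40))$. Then:
\begin{enumerate}
\item $\Psi_0*\nu\ge1-\beta\gamma$ on $P_L(0,10)$;
\item if $e(\lambda_{0,r_0})\ge\eps$, then $\int_{P_L(0,2)}(\Psi_0*\nu-1)\,d\sigma\ge\gamma$.
\end{enumerate}
\end{proposition}

The proof occupies the rest of this section.

\subsection{Reductions}
Let $\phi=G*\nu$, so that $\Psi_0*\nu=\Psi_1*\phi$. Both assertions are lower bounds for $\int\psi(\phi-1)\,d\sigma$. In (1) we take $\psi=\Psi_1(a-\cdot)$ with $a\in P_L(0,10)$. In (2) we take $\psi=\Psi_1*\mathbf 1_{P_L(0,2)}$, which equals $1$ on $P_L(0,1)$. These functions are nonnegative and supported in $P_L(0,12)$, with uniformly bounded derivatives of each order.

Let $Y=\pi(E\cap\overline{P(0,30)})$. By \eqref{eq:one}, for $z\in E\cap\overline{P(0,30)}$,
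\begin{equation}\label{eq:gain}
 \phi(z')-1=\int_{P(0,40)}\bigl(G(z'-w')-G(z-w)\bigr)\,d\lambda(w).
\end{equation}
The integrand is nonnegative, so $\phi\ge1$ on $Y$.

The functions $\Delta(z)$ and $\|z''\|$ are Lipschitz, and balls centered on $E$ have mass $r^k$. Hence the hypothesis gives, with $h=C\eps^{1/(2k+2)}$ and for all $z,w\in E\cap P(0,50)$,
\begin{equation}\label{eq:h}
 \Delta(z-w)\le h,\qquad\text{and in the mixed case}\quad\|z''-w''\|\le h.
\end{equation}
By compactness and Lemma~\ref{lem:iso}, as $\eps\to0$ we have $\nu\to\sigma$ weakly in $P_L(0,40)$ and $\sup_{P_L(0,25)}\dist(\cdot,Y)\to0$, uniformly in $\lambda$.

Let $a\in P_L(0,25)\setminus Y$, and take $z\in E\cap\overline{P(0,30)}$ with $z'$ nearest to $a$. For small $\eps$ we have $\|z\|<26$ by \eqref{eq:h}. So Lemma~\ref{lem:hole} applies, and gives $w_1,w_2\in E\cap P(0,30)$ with
\begin{equation}\label{eq:pair}
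 \|w_i'-a\|\le C\dist(a,Y),\qquad\|w_1''-w_2''\|\ge\Delta(w_1-w_2)\ge c\dist(a,Y).
\end{equation}
In particular, $\dist(\cdot,Y)\le Ch$ on $P_L(0,25)$.

\subsection{Pure models}
Here $G$ is smooth on $L$, since it equals $g_0(|x|^4)$ or $g_0(t^2)$. So $F=\psi(\phi-1)$ has uniformly bounded derivatives of each order. It is nonnegative on a set that is $Ch$-dense in $L$ for the Euclidean metric. We use the dual form of positive quadrature at scattered points; compare \cite{MNW01}.

Fix $J\ge1$. By compactness there is $\tau=\tau(J)>0$ such that the following holds. If a polynomial $p$ of degree less than $J$ has supremum norm $1$ on the unit cube, and $p\ge-\tau$ on a $\tau$-dense subset, then its mean is at least $\tau$. Tile $L$ by Euclidean cubes $Q$ of side $Ch/\tau$, and let $p$ be the Taylor polynomial of $F$ on $Q$. Then $|F-p|\le C_Jh^J$ on $Q$. Either $\sup_Q|p|\le C_Jh^J/\tau$, or the mean of $p$ is at least $\tau\sup_Q|p|$. In both cases the mean of $F$ on $Q$ is at least $\tau\sup_Q|F|-C_Jh^J$. Summing over the cubes that meet $\supp\psi$, we obtain
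\[
 \int F\,d\sigma\ge c_Jh^k\sup|F|-C_Jh^J.
\]

In case (2) there are $z,w_0\in E\cap P(0,2r_0)$ with $\Delta(z-w_0)\ge c\eps$. For $w\in P(w_0,c\eps/4)$ we have $G(z'-w')-G(z-w)\ge c\Delta(z-w)^4\ge c\eps^4$. By \eqref{eq:gain}, $F(z')\ge c\eps^{k+4}$. Choose $J$ so large that $h^J=o(\eps^{2k+4})$. Since $h\ge\eps$, the proposition follows with $\gamma=c\eps^{2k+4}$.

\subsection{The kernel on a mixed model}
From now on $L=W\times\R$ with $d=\dim W\ge1$. Lipschitz constants refer to the metric \eqref{eq:metric}, and $\partial_i$ denotes a spatial derivative in $W$.

\begin{lemma}\label{lem:kernel}
\begin{enumerate}
\item For $0<\ell\le1$, the function $\Omega_\ell(a)=\inf_{p\in W}\Lip(G-p\cdot x;P_L(a,\ell))$ satisfies $\int\Omega_\ell\,d\sigma\le C\ell$.
\item If $d\ge2$ or $q'(0)=0$, then $\partial_tG$ and $\partial_i\partial_jG$ are finite measures on $L$ whose Fourier transforms vanish at infinity.
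\end{enumerate}
\end{lemma}

\begin{proof}
We have $|G(x,t)-G(x,s)|\le C\bigl||t|^{1/2}-|s|^{1/2}\bigr|$ and, almost everywhere,
\begin{equation}\label{eq:grad}
 \nabla_xG(z)=g'(\|z\|)\,\frac{x}{|x|}\Bigl(q'(0)+\int_{(0,\infty)}\mathbf 1_{\{|x|>b|t|^{1/2}\}}\,dq'(b)\Bigr).
\end{equation}
The measure $dq'$ has mass at most one.

(1) Only $a=(x,t)\in P_L(0,2)$ matter. Consider the box $B(x,\ell)\times(t-\ell^2,t+\ell^2)$. The number $\Omega_\ell(a)$ is at most the $1/2$-H\"older constant of $G$ in time on this box, plus the oscillation of $\nabla_xG$ on it. The first is at most $C\min\{1,\ell|t|^{-1/2}\}$, whose integral is at most $C\ell$.

For the oscillation we consider the three bounded factors in \eqref{eq:grad}. The first is Lipschitz. The second oscillates by at most $C\ell/|x|$, which is integrable if $d\ge2$. If $d=1$, it is constant on the box unless $|x|\le\ell$. Finally, the indicator is constant on the box unless $\bigl||x|-b|t|^{1/2}\bigr|\le(1+b)\ell$. This set has measure at most $C\ell$, uniformly in $b$: integrate first in $x$ if $b\le1$, and first in $t$ if $b>1$.

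(2) The function $\partial_tG$ is integrable. Differentiate \eqref{eq:grad}. The term containing $q'(0)$ gives an integrable function when $d\ge2$. The term belonging to each $b$ gives an integrable function plus a measure that is absolutely continuous with respect to surface measure on the paraboloids $b^2t=\pm|x|^2$. Their total mass is bounded independently of $b$. The paraboloids have nonzero Gaussian curvature. So the Fourier transform of such a measure vanishes at infinity, by stationary phase \cite[Chapter~VIII]{Ste93} and approximation of its density in $L^1$. Dominated convergence in $b$ finishes the proof.
\end{proof}

\subsection{Mixed models}
Write $u(w)\in W^\perp$ for the spatial part of $w''$. By hypothesis there is $u_0$ such that $v=|u-u_0|$ satisfies $\int_{P(0,50)}v^2\,d\lambda\le C\eps$. Below, $\ell$ ranges over powers of two. For every $K>0$,
\begin{equation}\label{eq:cheb}
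 \sum_\ell\ell^2\,\lambda\bigl(P(0,50)\cap\{v>K\ell\}\bigr)\le CK^{-2}\eps.
\end{equation}

\emph{Step 1: the size of the holes.} Fix a small constant $c_1$. For $a\in P_L(0,20)\setminus Y$, let $\rho(a)$ be the least $\ell$ such that $\dist(\cdot,Y)\le c_1\ell$ on $P_L(a,\ell)$. Put $\rho=0$ on $Y$ and outside $P_L(0,20)$. Then $\dist(\cdot,Y)\le\rho\le Ch$ on $P_L(0,20)$.

If $c_1$ is small enough, $a$ lies in the convex hull of $Y\cap P_L(a,2\rho(a))$. So $a$ is the barycenter of a probability measure $\omega_a$ on that set, which we choose measurably in $a$. For $a\in Y$, let $\omega_a$ be the unit mass at $a$.

We claim that for every $p\in W^\perp$ and every Borel function $f\ge0$ on $L$,
\begin{equation}\label{eq:holes}
 \int f\rho^2\,d\sigma\le C\int_{P(0,40)}f^*(w')\,|u(w)-p|^2\,d\lambda(w),\qquad f^*(a)=\sup_{P_L(a,Ch)}f.
\end{equation}
Suppose that $\rho(a)=\ell$. By minimality, some point of $P_L(a,\ell/2)$ has distance between $c_1\ell/2$ and $c_1\ell$ from $Y$. Apply \eqref{eq:pair} to that point. One of $w_1,w_2$ satisfies $|u-p|\ge c\ell$, and a small ball around it shows that
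\[
 \lambda\bigl(\{w\in P(0,40):\|w'-a\|\le C\ell,\ |u(w)-p|\ge c\ell\}\bigr)\ge c\ell^k.
\]
By Fubini's theorem, $\int_{\{\rho=\ell\}}f\,d\sigma\le C\int_{P(0,40)\cap\{|u-p|\ge c\ell\}}f^*(w')\,d\lambda$. Multiplying by $\ell^2$ and summing proves \eqref{eq:holes}. In particular, $\int\rho^2\,d\sigma\le C\eps$.

\emph{Step 2: the main term.} Define numbers $S_\ell$ and signed measures $m_\ell$ by
\[
 S_\ell=\int_{\{\rho=\ell\}}\psi\,d\sigma,\qquad
 \int f\,dm_\ell=\int_{\{\rho=\ell\}}\psi(a)\Bigl(\int f\,d\omega_a-f(a)\Bigr)d\sigma(a).
\]
Only $\ell\le Ch$ occur, and $\sum\ell^2S_\ell\le C\eps$. With $F_\ell=G*m_\ell$ we have $\int\psi(\phi-1)\,d\sigma=I-\mathcal E$, where
\[
 I=\int\psi(a)\int(\phi-1)\,d\omega_a\,d\sigma(a)\ge0,\qquad\mathcal E=\sum_\ell\int F_\ell\,d(\nu-\sigma).
\]

In case (2) we have $\int_{P(0,2r_0)}|u-p|^2\,d\lambda\ge c\eps$ for every $p$. Fix $x_0\in W$ with $|x_0|=1/2$. Let $z\in E\cap\overline{P(0,30)}$ with $\|z'-(x_0,0)\|\le2r_0$, and let $w\in E\cap P(0,2r_0)$. Then $|x'-y'|\ge2|t-s|^{1/2}$, and both $\|z'-w'\|$ and $\|z-w\|$ lie in $[1/4,3/4]$. Hence
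\[
 G(z'-w')-G(z-w)\ge c\bigl(|x-y|-|x'-y'|\bigr)\ge c|u(z)-u(w)|^2.
\]
By \eqref{eq:gain}, $\phi(z')-1\ge c\eps$. Integrating over $a\in P_L((x_0,0),r_0)$ gives $I\ge4\gamma$, where $\gamma=c\eps$. The proposition will therefore follow from
\begin{equation}\label{eq:goal}
 \mathcal E\le\tfrac12I+o(\eps)\qquad\text{as }\eps\to0,
\end{equation}
uniformly in $\lambda$ and $\psi$.

\emph{Step 3: size estimates.} Tile $L$ by a grid $\mathcal Q_\ell$ of boxes with spatial side $\ell$ and duration $\ell^2$. Let $C_1\ell$ be their diameter plus $3\ell$, and put
\[
 [F]_\ell(a)=\sup_{P_L(a,C_1\ell)}|F|+\ell\Lip(F;P_L(a,C_1\ell)).
\]
Suppose that $\rho(b)=\ell$. Since $\omega_b$ has barycenter $b$, the function $G*\omega_b-G(\cdot-b)$ does not change if we subtract a linear function from $G$. Hence $[G*\omega_b-G(\cdot-b)]_\ell(a)\le C\ell\,\Omega_{C\ell}(a-b)$. Lemma~\ref{lem:kernel}(1) now gives
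\begin{equation}\label{eq:size}
 \sup|F_\ell|\le C\ell^2,\qquad\int[F_\ell]_\ell\,d\sigma\le C\ell^2S_\ell.
\end{equation}

Fix $K\ge1$. Split $\nu=\nu_\ell+\nu^\ell$ into the projections of the parts of $\lambda\restr P(0,40)$ where $v\le K\ell$ and where $v>K\ell$. By \eqref{eq:cheb} and \eqref{eq:size},
\begin{equation}\label{eq:high}
 \sum_\ell\int|F_\ell|\,d\nu^\ell\le CK^{-2}\eps.
\end{equation}
The part of $\{v\le K\ell\}$ above a box $Q\in\mathcal Q_\ell$ has diameter at most $CK\ell$, so $\nu_\ell(Q)\le C_K\sigma(Q)$. Therefore
\begin{equation}\label{eq:crude}
 \mathcal E\le CK^{-2}\eps+C_K\sum_\ell\ell^2S_\ell=CK^{-2}\eps+C_K\int\psi\rho^2\,d\sigma.
\end{equation}

\emph{Step 4: the case $d=1$ and $q'(0)>0$.} Here $G$ has a corner along the time axis, and this makes $I$ larger by a logarithm. Fix a small $\tau>0$, and let $\tau'=c\tau$ be such that $\psi(a)\ge\tau$ implies $\psi\ge\tau/2$ on $P_L(a,4\tau')$. Let $z,w\in E\cap P(0,40)$ satisfy $\tau'/2\le\|z'-w'\|\le1/2$. By convexity of $q$ and \eqref{eq:h},
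\[
 G(z'-w')-G(z-w)\ge c_\tau q'(0)\bigl(|x-y|-|x'-y'|\bigr)\ge c_\tau\frac{|u(z)-u(w)|^2}{|x'-y'|+h}.
\]
Write $x_a$ for the spatial part of $a\in L$, and put
\[
 f_b(a)=\frac{\mathbf 1_{\{\tau'\le\|a-b\|\le1/4\}}}{|x_a-x_b|+h}.
\]
Let $b\in\supp\psi$ and let $z\in E\cap\overline{P(0,30)}$ project into $\supp\omega_b$, so that $\|z'-b\|\le Ch$. We apply \eqref{eq:holes} with $f=f_b$ and $p=u(z)$, and use \eqref{eq:gain}. For small $\eps$ this gives $\phi(z')-1\ge c_\tau\int f_b\rho^2\,d\sigma$. Since $d=1$, we have $\int\psi(b)f_b(a)\,d\sigma(b)\ge c_\tau\log(1/h)$ whenever $\psi(a)\ge\tau$. Hence
\[
 \int\psi\rho^2\,d\sigma\le C\tau\eps+\frac{C_\tau I}{\log(1/h)}.
\]
Insert this in \eqref{eq:crude}. Choosing first $K$, then $\tau$, and then $\eps$ proves \eqref{eq:goal}.

\emph{Step 5: the case $d\ge2$ or $q'(0)=0$.} Let $\varphi$ be a smooth even probability density on $L$ with small support. Write $G=G*\varphi+\widetilde G$. As $\eps\to0$, the function $G*\varphi*(\nu-\sigma)$ tends to zero in $C^2(P_L(0,15))$. Its integral against $m_\ell$ is therefore $o(1)\ell^2S_\ell$, and $G*\varphi$ contributes $o(\eps)$ to $\mathcal E$.

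The functions $\widetilde F_\ell=\widetilde G*m_\ell=F_\ell-\varphi*F_\ell$ are supported in $P_L(0,15)$. They satisfy \eqref{eq:size} and \eqref{eq:high} with constants independent of $\varphi$. It remains to estimate $\sum_\ell\int\widetilde F_\ell\,d(\nu_\ell-\sigma)$.

Fix $0<\tau<1$ and a large number $K'$. Call a box $Q\in\mathcal Q_\ell$ that meets $P_L(0,15)$ \emph{good} if
\begin{itemize}
\item $\dist(Q,Y)\le\ell$, and
\item $v(w)\le\ell/K'$ for all $w\in E\cap P(0,40)$ with $\dist(w',Q)\le K'\ell$.
\end{itemize}
Call it \emph{bad} otherwise. On a good box $\nu_\ell=\nu$. If $K'=K'(\tau)$ is large and $K'\ell\le1$, then for every good box and every Lipschitz function $F$,
\[
 \Bigl|\int_QF\,d(\nu-\sigma)\Bigr|\le\tau\int_Q[F]_\ell\,d\sigma.
\]
Indeed, take $z\in E\cap\overline{P(0,30)}$ with $\dist(z',Q)\le\ell$. As $K'\to\infty$, every limit of $\lambda_{z,\ell}$ is a uniform measure supported in $L$, so it is $\sigma$ by Lemma~\ref{lem:iso}. All points of $E\cap P(0,40)$ above $Q$ lie within $C\ell$ of $z$. The inequality then follows from the Arzel\`a--Ascoli theorem. Thus the good boxes contribute at most $C\tau\sum\ell^2S_\ell\le C\tau\eps$.

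Let $V_\ell$ be the total measure of the bad boxes in $\mathcal Q_\ell$. If the first condition fails, then $\rho>\ell$ on $Q$. If the second fails, then $P(0,50)\cap\{v>\ell/2K'\}$ has mass at least $c_\tau\ell^k$ above the $2K'\ell$-neighborhood of $Q$. These neighborhoods have overlap at most $C_\tau$. By Step~1 and \eqref{eq:cheb},
\begin{equation}\label{eq:bad}
 \sum_{\ell\le Ch}\ell^2V_\ell\le C_\tau\eps.
\end{equation}
Let $\theta_\ell$ be the restriction of $\nu_\ell-\sigma$ to the bad boxes, and let $\zeta$ be the uniform probability density on $P_L(0,\tau\ell)$. Since $|\theta_\ell|(Q)\le C_K\sigma(Q)$,
\begin{equation}\label{eq:smooth}
 \int|\widetilde F_\ell-\zeta*\zeta*\widetilde F_\ell|\,d|\theta_\ell|\le C_K\tau\ell^2S_\ell,\qquad\|\zeta*\theta_\ell\|_2^2\le C_{K,\tau}V_\ell.
\end{equation}

Now apply Taylor's formula in the definition of $m_\ell$, to first order in time and second order in space. The linear spatial term cancels, and we obtain
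\[
 m_\ell=\ell^2\Bigl(\partial_tB_0+\sum_{i,j}\partial_i\partial_jB_{ij}\Bigr).
\]
Each $B$ is the integral, over $a\in\{\rho=\ell\}$ against $\psi\,d\sigma$, of signed measures of bounded mass in $P_L(a,C\ell)$. Thus $\|\zeta*B\|_1\le CS_\ell$ and $\|\zeta*B\|_\infty\le C_\tau$. By Plancherel's theorem,
\begin{equation}\label{eq:planch}
 \|\zeta*\widetilde F_\ell\|_2\le C_\tau\,\Lambda(\varphi)\,\ell^2S_\ell^{1/2},
\end{equation}
where $\Lambda(\varphi)$ is the largest supremum norm of the Fourier transforms of $\partial_t\widetilde G$ and $\partial_i\partial_j\widetilde G$. By Lemma~\ref{lem:kernel}(2), $\Lambda(\varphi)\to0$ as the support of $\varphi$ shrinks to the origin.

Combining \eqref{eq:high} and \eqref{eq:bad}--\eqref{eq:planch} with the Cauchy--Schwarz inequality, we find
\[
 |\mathcal E|\le\bigl(CK^{-2}+C_K\tau+C_{K,\tau}\Lambda(\varphi)+o(1)\bigr)\eps.
\]
Choose $K$, $\tau$, $\varphi$ and $\eps$ in this order. This proves \eqref{eq:goal} and completes the proof of Proposition~\ref{prop:key}.\qed

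\section{Construction of the graphs}

\begin{proof}[Proof of Theorem~\ref{thm:pinched}]
\emph{Step 1: normalization.} Call $\lambda_0\in\U$ \emph{isometric} if the projection onto some $k$-dimensional model is an isometry on its support. Suppose that $\eta_i\to0$ and that $\T_i\subset\U^{\eta_i}$ are nonempty, compact and invariant. A subsequence converges in Hausdorff distance to a compact subset of $\U$. The limit is invariant because supports converge, so it contains an isometric measure by Proposition~\ref{prop:flat}.

Together with Lemma~\ref{lem:tan}, this has the following consequence. Given $\eta'>0$, if $\eta$ is small enough, then $k\in\{1,\dots,n+2\}$. Moreover, at $\mu$-a.e.\ $z$, all tangents of $\Theta_*(z)^{-1}\mu$ are within $\eta'/3$ of $\U$, and one of them is within $\eta'/3$ of an isometric measure.

We will choose a small $\beta$, then $\eps$ and $\gamma$ as in Proposition~\ref{prop:key}, then $\eta'$, and finally $\eta$. Up to rotations there are at most two models of dimension $k$. So $\eps$, $\eta'$ and $\eta$ can be chosen independently of the model.

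By exhaustion it suffices to show that every Borel set of positive measure contains a compact graph of the required slope with positive measure. Inside the given set, use Egorov's theorem and multiply $\mu$ by a constant. This gives a compact set $A$ of positive measure on which $\Theta_*$ is as close to $1$ as we wish, and such that
\begin{equation}\label{eq:A}
 \dist(\mu_{z,r},\U)\le\eta',\qquad\tfrac12r^k\le\mu(P(z,r))\le2r^k
\end{equation}
for all $z\in A$ and all $r$ below some threshold. Now blow up at a typical point of $A$. After a translation and a dilation, we may assume that \eqref{eq:A} holds for $r\le R$, that $\mu(A\cap P(0,1))\ge1/2$, and that $\mu$ is within $\eta'$ of an isometric measure $\lambda_0$. Let $L$ be the model of $\lambda_0$, and replace $A$ by $A\cap\overline{P(0,1)}$.

\emph{Step 2: stopping scales.} By Lemma~\ref{lem:iso}, $D(z-w)=0$ for all $z,w\in\supp\lambda_0$. So for small $\eta'$ we have $e(\mu_{z,r})\le\eps$ for all $z\in A$ and $r_0\le r\le R$. For $z\in A$ define
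\[
 j(z)=\inf\{j\ge1:e(\mu_{z,r_02^{-j}})>\eps\}\in\{1,2,\dots,\infty\}.
\]
Since $R=2^{13}r_0$,
\begin{equation}\label{eq:before}
 e(\mu_{z,R2^{-j}})\le\eps\qquad\text{for }0\le j\le j(z)+1.
\end{equation}
If $\eps$ and $\eta'$ are small in terms of $\alpha$, then
\begin{equation}\label{eq:graph}
 \|z''-w''\|\le(\kappa_L+\alpha)\|z'-w'\|\qquad\text{for $z,w\in A$ with }\|z-w\|\ge2^{-j(z)}.
\end{equation}
To see this, take $0\le j\le j(z)$ with $2^{-j}\le\|z-w\|\le2^{1-j}$. Along a sequence of counterexamples with $\eps,\eta'\to0$, the measures $\mu_{z,2^{-j}}$ subconverge to some $\lambda\in\U$ with $e(\lambda_{0,R})=0$. By \eqref{eq:A}, the rescaled points $w$ subconverge to a nonzero point of $\supp\lambda\cap\overline{P(0,2)}$. This contradicts the slope bound in Lemma~\ref{lem:iso}.

By \eqref{eq:graph}, the compact set $\{z\in A:j(z)=\infty\}$ is a graph of slope at most $\kappa_L+\alpha$. We show that its complement in $A$ has measure at most $C\beta$.

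\emph{Step 3: the martingale.} Let $M_j=\Psi_j*\pi_\#(\mu\restr P(0,100))$. By \eqref{eq:Psi}, $M_j=G_j*M_{j+1}$. If $\eta'$ is small in terms of $\beta,\eps,\gamma$, then for all $z\in A$,
\begin{align}
 M_0&\le1+\beta\gamma&&\text{on }P_L(0,3),\label{eq:M0}\\
 M_j&\ge1-2\beta\gamma&&\text{on }P_L(z',8\cdot2^{-j}),\quad0\le j\le j(z)+1,\label{eq:M1}\\
 \int_{P_L(z',2^{1-j})}(M_j-1)\,d\sigma&\ge\tfrac12\gamma2^{-jk}&&\text{if }j=j(z)<\infty.\label{eq:M2}
\end{align}
The first bound holds because $\mu$ is close to $\lambda_0$, by Lemma~\ref{lem:iso}. For the other two, discard the mass outside $P(z,40\cdot2^{-j})$, which only decreases $M_j$, and consider $\mu_{z,2^{-j}}$. This measure is within $\eta'$ of $\U$ and satisfies \eqref{eq:before}. The conditions on $e$ in Proposition~\ref{prop:key} are closed under weak limits, and the left sides of its conclusions are weakly lower semicontinuous. So \eqref{eq:M1} and \eqref{eq:M2} follow by compactness.

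Let $X_0$ be uniformly distributed on $P_L(0,3)$. Let the increments $X_{j+1}-X_j$ have density $G_j$ and be independent of each other and of $X_0$. Then $\|X_{j+1}-X_j\|<2^{-j}$, and
\[
 Z_j=M_j(X_j)-1+2\beta\gamma
\]
is a martingale. By \eqref{eq:M0} and \eqref{eq:M1}, $0\le Z_0\le3\beta\gamma$. Put
\[
 O_j=\bigcup_{z\in A,\ j(z)\ge j}P_L(z',2^{1-j}),\qquad T=\inf\{j:X_j\notin O_j\}.
\]
The set $O_j$ contains the $2^{-j}$-neighborhood of $O_{j+1}$, and $O_0\subset P_L(0,3)$. Hence $X_j\in O_j$ implies $T>j$, and the law of $X_j$ agrees with $3^{-k}\sigma$ on $O_j$.

If $X_j\in O_j$, then $X_{j+1}\in P_L(z',6\cdot2^{-j-1})$ for some $z\in A$ with $j(z)\ge j$. Then $Z_{j+1}\ge0$ by \eqref{eq:M1}. Therefore the stopped martingale $Z_{j\wedge T}$ is nonnegative.

\emph{Step 4: packing.} By the Vitali covering lemma there are points $z_i\in A$ with $j_i=j(z_i)<\infty$ such that the balls $P_L(z_i',2^{2-j_i})$ are disjoint, and their fivefold dilates cover $\pi(\{z\in A:j(z)<\infty\})$. Consider the events
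\[
 H_i=\{X_{j_i}\in P_L(z_i',2^{1-j_i})\}.
\]
On $H_i$ we have $T>j_i$, and $X_j\in P_L(z_i',2^{2-j_i})$ for all $j\ge j_i$. In particular, these events are disjoint. By \eqref{eq:M2}, for every $J$,
\[
 \frac{\gamma}{2\cdot3^k}\sum_{j_i\le J}2^{-j_ik}\le\sum_{j_i\le J}\mathbb E[Z_{j_i}\mathbf 1_{H_i}]=\sum_{j_i\le J}\mathbb E[Z_{J\wedge T}\mathbf 1_{H_i}]\le\mathbb E[Z_0]\le3\beta\gamma.
\]
Thus $\sum_i2^{-j_ik}\le C\beta$. By \eqref{eq:graph} and \eqref{eq:bilip}, a point of $A$ that projects into $P_L(z_i',20\cdot2^{-j_i})$ lies in $P(z_i,40\cdot2^{-j_i})$. With \eqref{eq:A} we conclude that
\[
 \mu(\{z\in A:j(z)<\infty\})\le C\sum_i2^{-j_ik}\le C\beta,
\]
where $C$ depends only on $k$. Choose $\beta$ with $C\beta\le1/4$. The graph $\{z\in A:j(z)=\infty\}$ then has measure at least $1/4$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:two}]
Assume \eqref{eq:density}. Then $\mu\ll\HP$, because $\Theta^*<\infty$ almost everywhere, and Theorem~\ref{thm:pinched} applies for every $\alpha$. If $k\ne2$ or $\kappa=0$, then $\kappa_L=0$ for every $k$-dimensional model. This proves one direction of both theorems.

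The converse is standard; compare \cite{Mat22}. Suppose that $\mu\ll\HP$, and let $\Gamma$ be a graph of slope at most $\kappa_L+\alpha$, which we may take closed. By \eqref{eq:bilip}, $\pi_\#(\mu\restr\Gamma)=f\sigma$ with $f$ locally integrable. Also $\mu(P(z,r)\setminus\Gamma)=o(r^k)$ for $\HP$-a.e.\ $z\in\Gamma$ \cite[2.10.19]{Fed69}. Lebesgue's theorem on $L$ and \eqref{eq:bilip} now give
\[
 0<(1+\alpha)^{-k}f(z')\le\Theta_*(z)\le\Theta^*(z)\le f(z')<\infty\qquad\text{for $\mu$-a.e.\ }z\in\Gamma.
\]
If $\mu$ is concentrated on countably many such graphs for every $\alpha>0$, then \eqref{eq:density} follows.
\end{proof}

\end{document}
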